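\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,url}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\title{Power Savings for Geometric Sidon Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We obtain power savings for two problems of Erd\H{o}s about repeated distances between lattice points. Our main result is that every Sidon subset of $\{1^2,\dots,n^2\}$ has size $O(n^{1-c})$ for an absolute constant $c>0$, so the maximum size is not $n^{1-o(1)}$. We also prove that a subset of the $n\times n$ grid with no isosceles triangle has size $O(n^{2-c})$. Both theorems improve bounds of Croot, Mao, Pohoata, Sheffer and Yip. The proofs rest on a positivity property of a weighted count of rational rotations, and on an inverse theorem with polynomial bounds for the equation $x_1^2+x_2^2=x_3^2+x_4^2$.
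\end{abstract}
\maketitle

\section{Introduction}

How many points can be selected from a given set if certain distances are not allowed to repeat? Clemen, F\"uhrer and Roche-Newton~\cite{CFR} recently proved that any $n$ points in the plane contain $\Omega(n^{1/3})$ points with all distances distinct. In the other direction, Lee, Pohoata and Zhu~\cite{LPZ} used number fields of growing degree to build sets in which every such subset has size $O(n^{1/2-c})$.

For the corresponding problems in the ordinary integer lattice, the best upper bounds come from the sieve of Croot, Mao, Pohoata, Sheffer and Yip~\cite{CMPSY}. It exploits integers with many representations by a quadratic form, so the divisor bound limits its gain to a factor $n^{o(1)}$. In this paper we gain a power of $n$ in two of these problems.

\subsection*{Notation}
We write $X\ll Y$, $Y\gg X$, $X=O(Y)$ or $Y=\Omega(X)$ if $|X|\le CY$ for an absolute constant $C$. We put $[n]=\{1,\dots,n\}$, $e(x)=e^{2\pi ix}$ and $\T=\mathbb R/\Z$, and we identify $\Z^2$ with $\Z[i]$. The Euclidean norm is $|\cdot|$, while $\|x\|$ is the distance from $x$ to the nearest integer. The symbol $\E$ denotes an average, and $L^p$ norms on finite sets are normalised by averaging.

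\subsection*{Sidon sets of squares.}
A set of integers is a \emph{Sidon set} if its pairwise sums are distinct. Alon and Erd\H{o}s~\cite{AE} studied the largest Sidon subset of $\{1^2,\dots,n^2\}$, and Problem~773 in~\cite{Bloom} asks whether its size is $n^{1-o(1)}$. The best lower bound is $\Omega(n^{2/3})$, due to Lefmann and Thiele~\cite{LT}. The upper bound $O(n/(\log n)^{1/4})$ from~\cite{AE} was improved in~\cite{CMPSY} to $n\exp(-c\log n/\log\log n)$. We answer the question in the negative.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every Sidon subset of $\{1^2,\dots,n^2\}$ has size $O(n^{1-c})$. More generally, if $A_1,A_2\subset[n]$ and $|A_1||A_2|\ge n^{2-2c}$, then there are at least $|A_1|^2|A_2|^2n^{-2-o(1)}$ solutions to
\[
x^2+y^2=x'^2+y'^2,\qquad x,x'\in A_1,\quad y,y'\in A_2,\quad \{x,y\}\ne\{x',y'\}.
\]
\end{theorem}

Geometrically, two sets of this size on the two coordinate axes always have a repeated distance between them.

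\subsection*{Isosceles-free sets in the grid.}
Erd\H{o}s~\cite[p.~120]{Er73} suggested in 1973 that a subset of $[n]^2$ with no isosceles triangle has size $O(n^{2-c})$. Ellenberg and Jain~\cite{EJ} asked whether there are well-distributed examples of size $n^{2-\eps}$ for small $\eps$, and the problem has since become a benchmark for machine search~\cite{CEWW}. The best known bounds are $\Omega(n)$, due to Korsky~\cite{Ko}, and $O(n^2\exp(-c\log n/\log\log n))$, from~\cite{CMPSY}. See~\cite{Ko} for the history, where the power saving is listed as open. We confirm Erd\H{o}s's suggestion.

\begin{theorem}\label{thm:iso}
There is an absolute constant $c>0$ such that every $S\subset[n]^2$ with $|S|\ge n^{2-c}$ spans at least $|S|^3n^{-2-o(1)}$ non-degenerate isosceles triangles. In particular, an isosceles-free subset of $[n]^2$ has size $O(n^{2-c})$.
\end{theorem}

In both problems we seek two vectors of equal length. Cauchy--Schwarz supplies many such pairs, but at these densities they could all be trivial. We therefore count only pairs $(\alpha\beta,\bar\alpha\beta)$, where $\alpha,\beta\in\Z[i]$ and $|\alpha|$ is about $n^{1/100}$. Trivial pairs are then negligible, but the count is no longer a sum of squares. We show that, with suitable weights, it is a sum of squares up to a power-saving error on combinations of quadratic phases. We then show that arbitrary sets can be replaced by such combinations.

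Power savings were obtained from positivity by Green~\cite{Gr} for shifted prime differences and by OpenAI~\cite{OAI} for square differences. Green and Sawhney~\cite{GS} controlled sums over Gaussian products by Gowers norms, using concatenation~\cite{TZ,PP,KKL}. We begin in the same way, but need a version of concatenation which does not raise the degree, in the spirit of the relative concatenation of~\cite{DKKST}. Our use of dual functions follows Peluse and Prendiville~\cite{PP}.

Section~\ref{sec:tools} contains the tools, and Section~\ref{sec:pos} the positivity statement. We prove the inverse theorem in Section~\ref{sec:inv} and Theorem~\ref{thm:main} in Section~\ref{sec:sidon}. Theorem~\ref{thm:iso} is proved in Section~\ref{sec:iso}, independently of Sections~\ref{sec:inv} and~\ref{sec:sidon}.

\section{Tools}\label{sec:tools}

Throughout,
\[
N=2n,\quad H=N^{1/100},\quad T=N/H,\quad I=[-N,N]\cap\Z,\quad \D=\{z\in\Z[i]:|z|\le N\}.
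\]
We let $\delta=N^{-\tau}$, where $\tau>0$ is small and fixed, and $N$ is large in terms of $\tau$. We write $X\lesssim Y$ if $X\le\delta^{-C}Y$ for a constant $C$ independent of $\tau$ and $N$. The constants in a conclusion may depend on those in the hypothesis, and $\tau$ is small in terms of all of them. Thus $N^{o(1)}\lesssim1$, and every quantity which is $\lesssim1$ is at most $H^{1/100}$. A subset is \emph{dense} if its relative density is $\gtrsim1$, and a function is \emph{bounded} if its modulus is $\lesssim1$. Functions on $I$ are extended by zero.

Suppose that $q\lesssim1$ and $\|qx_j-y_j\|\le\eps$ for all $j$, with $y_j$ real. By pigeonholing there is $\gamma$ with $\|x_j-y_j/q-\gamma\|\le\eps$ for a dense set of $j$. We call this \emph{dividing by $q$}.

\subsection{Exponential sums}
We use the following forms of Weyl's inequality, Vinogradov's lemma and the large sieve. They come from Proposition~2.2 of the erratum to~\cite{GT12} (after translating the box), \cite[Lemma~3.2]{GT12} and~\cite{Hu} respectively.

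\begin{theorem}\label{thm:classical}
\leavevmode
\begin{enumerate}
\item[(a)] Let $P=\sum_j c_jx_1^{j_1}\cdots x_k^{j_k}$ be a real polynomial of degree at most $4$, with $k\le6$. Let $X\subset\prod_i[-N_i,N_i]$ be a box, where all $N_i\ge H$. If $|\sum_{x\in X}e(P(x))|\gtrsim\prod_iN_i$, then there is a positive integer $q\lesssim1$ with $\|qc_j\|\lesssim\prod_iN_i^{-j_i}$ for all $j\ne0$.
\item[(b)] Let $L\ge H^{1/3}$ and $\eps\le1/H$. If $\|j\theta\|\le\eps$ for $\gtrsim L$ integers $|j|\le L$, then $\|q\theta\|\lesssim\eps/L$ for some positive integer $q\lesssim1$.
\item[(c)] If $\Psi$ is bounded and supported on $\{\beta\in\Z^2:|\beta|\le2T\}$, then the set of $\xi\in\T^2$ with $|\sum_\beta\Psi(\beta)e(\xi\cdot\beta)|\gtrsim T^2$ is covered by $\lesssim1$ balls of radius $1/T$.
\end{enumerate}
\end{theorem}

Let $P$ be a real polynomial on $\Z^2$ of degree at most $2$, with $P(0)=0$. We say that $P$ has \emph{height at most $Q$} if
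\begin{equation}\label{eq:height}
P(z)=P_0(z)/q+P_\infty(z/N),
\end{equation}
where $q\in\{1,\dots,\lfloor Q\rfloor\}$, the coefficients of $P_0$ are integers, and those of $P_\infty$ lie in $[-Q,Q]$.

\begin{cor}\label{cor:weyl}
\leavevmode
\begin{enumerate}
\item[(a)] If $P$ is as above and $|\E_{z\in\D}e(P(z))|\gtrsim1$, then $P$ has height $\lesssim1$.
\item[(b)] Let $\Phi(a,\beta)$ be a real polynomial on $\Z^2\times\Z^2$ of degree at most $4$. For $a\in[-H,H]^2$, let $\Omega_a$ be empty or a disc about $0$ of radius at most $2T$. Suppose that $\sum_a|\sum_{\beta\in\Omega_a}e(\Phi(a,\beta))|\gtrsim N^2$. Then there is a positive integer $q\lesssim1$ such that $\|qc\|\lesssim H^{-j}T^{-k}$ whenever $c$ is the coefficient of a monomial of degree $j$ in $a$ and degree $k\ge1$ in $\beta$.
\end{enumerate}
\end{cor}

\begin{proof}
For (b), tile the plane by squares of side $\lfloor\delta^CT\rfloor$ with $C$ large. The squares meeting the boundary of $\Omega_a$ contribute negligibly, and $\lesssim1$ squares are involved in all. Hence one square $X$ satisfies $\sum_a|\sum_{\beta\in X}e(\Phi(a,\beta))|\gtrsim N^2$. Apply Cauchy--Schwarz in $a$, and then Theorem~\ref{thm:classical}(a) to $\Phi(a,\beta)-\Phi(a,\beta')$. For (a), tile $\D$ in the same way and apply Theorem~\ref{thm:classical}(a) directly.
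\end{proof}

\subsection{Box norms}
Let $\mathcal C$ denote complex conjugation. The box norm of a function $\Psi$ on a product $X_1\times X_2\times X_3$ of finite sets is given by
\[
\|\Psi\|_\square^8=\E_{x_i^0,x_i^1\in X_i}\prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}\Psi(x_1^{\omega_1},x_2^{\omega_2},x_3^{\omega_3}),
\]
where $|\omega|=\omega_1+\omega_2+\omega_3$. Call a function \emph{simple} if it is a product of functions of modulus at most $1$, each independent of one of the three variables. Three applications of Cauchy--Schwarz give
\begin{equation}\label{eq:box}
|\E\,\Psi b|\le\|\Psi\|_\square\qquad\text{for all simple }b.
\end{equation}
Let $\mathbf G=(G_1,G_2,G_3)$ be a triple of subgroups of a finite abelian group $G$, and let $f:G\to\mathbb C$ satisfy $|f|\le1$. Put $f_x(y,z,w)=f(x+y+z+w)$ and
\[
\cD_{\mathbf G}f(x)=\E_{h\in G_1\times G_2\times G_3}\prod_{\omega\ne0}\mathcal C^{|\omega|}f(x+\omega\cdot h),\qquad
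\|f\|_{\mathbf G}^8=\E\,f\,\cD_{\mathbf G}f=\E_x\|f_x\|_\square^8 ,
\]
the box norm being taken over $G_1\times G_2\times G_3$. It is standard that $\|f\|_{\mathbf G}$ is symmetric in the $G_i$, that it does not decrease when they are replaced by subgroups, and that $|\E\,g\,\cD_{\mathbf G}f|\le\|g\|_{\mathbf G}$.

\begin{lemma}\label{lem:concat}
If $|f|\le1$, then $|\E\,\cD_{\mathbf G}f\,\ol{\cD_{\mathbf G'}f}|^{64}\le\|f\|_{(G_1\cap G_1',\,G_2\cap G_2',\,G_3+G_3')}$.
\end{lemma}

\begin{proof}
Put $g=\cD_{\mathbf G}f$, $K_i=G_i\cap G_i'$ and $\eta=\|g\|^8_{(K_1,K_2,G_3')}$. By the facts above, the left-hand side is at most $\eta^8$. For $x\in G$, $a\in G_1$ and $b\in G_2$, define on $K_1\times K_2\times G$
\[
p(y,z,w)=\ol{f(x+a+z+w)f(x+b+y+w)}\,f(x+a+b+w)
\]
and $\Psi(y,z,w)=\E_{c\in G_3}(f_xp)(y,z,w+c)$. Note that $p$ is simple. Substituting $h=(a-y,b-z,c)$ in the definition of $g$ gives $g_x=\E_{a,b}\,p\ol\Psi$. Now $\|g_x\|^8_\square$ is an average of correlations of $g_x$ with simple functions. By \eqref{eq:box} and H\"older's inequality,
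\[
\eta^8\le\E_{x,a,b}\|\Psi\|_\square^8,
\]
with the box norm taken over $K_1\times K_2\times G_3'$.

Since $\Psi$ is $G_3$-invariant in $w$, we may replace $G_3'$ by $G_3+G_3'$ without changing this norm. Expand $\|\Psi\|_\square^8$. By the same invariance, one of the eight copies of $\Psi$ can be replaced by $f_xp$. The other seven form a simple function of the variables of this copy. Hence $\|\Psi\|^8_\square\le\|f_x\|_\square$ on $K_1\times K_2\times(G_3+G_3')$, and we average over $x$.
\end{proof}

For $f:I\to\mathbb C$ with $|f|\le1$ and positive integers $a,b,c\le N$, define
\[
\cD_{a,b,c}f(x)=\frac{abc}{N^3}\sum_{h\in a\Z\times b\Z\times c\Z}\ \prod_{\omega\ne0}\mathcal C^{|\omega|}f(x+\omega\cdot h),\qquad
\|f\|^8_{a,b,c}=\frac1N\sum_xf(x)\cD_{a,b,c}f(x).
\]
Thus $\|f\|_{1,1,1}$ is the Gowers $U^3$ norm. Each value of $h_3$ contributes a non-negative amount to $\|f\|_{a,b,c}^8$, so
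\begin{equation}\label{eq:gcd}
\|f\|^8_{a,b,c}\le c\|f\|^8_{a,b,1}.
\end{equation}
Integers with a common multiple at most $N$ have a common multiple $M\in[20N,40N]$. For such integers, these definitions agree with those for the corresponding subgroups of $\Z/M\Z$, up to powers of $M/N$. Therefore $\|f\|_{a,b,c}\ll\|f\|_{d,d,d}$ if $a,b,c$ divide $d\le N$. Similarly, if $aa',bb',c,c'$ have a common multiple at most $N$, then
\begin{equation}\label{eq:concat}
\frac1N\Big|\sum_x\cD_{a,b,c}f(x)\ol{\cD_{a',b',c'}f(x)}\Big|\ll\|f\|_{aa',bb',\gcd(c,c')}^{1/64}.
\end{equation}

From the inverse theory of the $U^3$ norm we need only the first step, which has polynomial bounds. It is due to Gowers~\cite{Go98}. The version below is obtained by applying \cite[Section~5]{GT08} in $\Z/20N\Z$.

\begin{theorem}\label{thm:gowers}
Let $f:I\to\mathbb C$ be bounded, with $\|f\|_{1,1,1}\gtrsim1$. Then there are a dense set $S\subset[-2N,2N]\cap\Z$ and a map $\phi:S\to\T$ such that
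\[
\Big|\sum_xf(x+k)\ol{f(x)}e(\phi(k)x)\Big|\gtrsim N\qquad(k\in S),
\]
and the graph $\Gamma\subset\Z\times\T$ of $\phi$ satisfies $|l\Gamma-l'\Gamma|\lesssim N$ for all $l,l'\le1000$.
\end{theorem}

Let $l<1000$, and let $X$ be a \emph{fibre} of $l\Gamma-l\Gamma$, that is, the set of its points with a given first coordinate. Since $\Gamma$ is a graph, $|\Gamma||X|=|\Gamma+X|\lesssim N$. Hence every fibre has $\lesssim1$ points.

\section{Counting rotations}\label{sec:pos}

Let $\cA$ be the set of $\alpha=u+iv\in\Z[i]$ with $H/2<|\alpha|\le H$ and $uv(u^2-v^2)\ne0$. For $\alpha\in\cA$ and functions $F,F'$ on $\D$, put
\[
B_\alpha(F,F')=\frac{|\alpha|^2}{\pi N^2}\sum_{\beta\in\Z[i]:\,|\alpha\beta|\le N}F(\alpha\beta)\ol{F'(\bar\alpha\beta)}.
\]
With $\beta=s+it$ we have $\alpha\beta=L_1+iL_2$ and $\bar\alpha\beta=L_3+iL_4$, where
\[
L_1=us-vt,\qquad L_2=ut+vs,\qquad L_3=us+vt,\qquad L_4=ut-vs.
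\]
A \emph{quadratic phase} is a function $\chi(x)=e(\theta x^2+\gamma x)$ on $\Z$. We write $(f\otimes g)(x+iy)=f(x)g(y)$.

\begin{lemma}\label{lem:pos}
There are an absolute constant $c_0>0$ and a weight $W:\cA\to\mathbb R$ with $|W|\le N^{o(1)}$ for which $B=\E_{\alpha\in\cA}W(\alpha)B_\alpha$ has the following property. If $F=\sum_jc_j\,\chi_j\otimes\chi_j'$, where $\chi_j,\chi'_j$ are quadratic phases and $\sum_j|c_j|\le M$, then
\[
\operatorname{Re}B(F,F)\ge|\E_\D F|^2-O(M^2N^{-c_0}).
\]
\end{lemma}

\begin{proof}
Let $Q=\delta^{-C}$ with $C$ large, and $R=Q^6$. We will take $c_0=\tau$, for a sufficiently small absolute $\tau$.

The weight is an analogue of Heath-Brown's approximation to the von Mangoldt function~\cite{HB}. For a prime $p$, let $\rho_p$ be the proportion of units in $\Z[i]/p$. Then $\rho_p\ge1/2$ and $\rho_p=1-O(1/p)$. Put
\[
\omega_p(\alpha)=\rho_p^{-1}1_{p\nmid|\alpha|^2}-1,\qquad W(\alpha)=\sum_{r\le R\text{ squarefree}}\ \prod_{p\mid r}\omega_p(\alpha).
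\]
We have $|\omega_p|\le1$, and $\omega_p(\alpha)\ll1/p$ unless $p$ divides $|\alpha|^2$. The divisor bound gives $|W|\le\prod_{p\le R}(1+|\omega_p|)\le N^{o(1)}$.

Let $q\le R$. Suppose that $\Psi(a,\xi)$ has modulus at most $1$, depends on $a$ only modulo $q$, and is $R$-Lipschitz in $\xi$. Then
\begin{equation}\label{eq:W}
\E_{\alpha\in\cA}W(\alpha)\Psi(\alpha,\alpha/H)=\E_{a\in(\Z[i]/q)^\times}\,\E_{1/2<|\xi|\le1}\Psi(a,\xi)+O(R^4/H).
\end{equation}
Indeed, for each $r$ we split into residue classes modulo $qr$ and replace the sum by an integral, with error $O(R^3/H)$. The terms with $r\nmid q$ then vanish, because each $\omega_p$ has mean zero. The others sum to $\prod_{p\mid q}(1+\omega_p)$, the normalised indicator function of the units.

Now consider a single product $F=\chi\otimes\chi'$, and write it as
\[
F(z)=e(\kappa|z|^2+P(z)),\qquad P(x+iy)=\lambda y^2+\gamma_1x+\gamma_2y.
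\]
If $P$ has height at most $Q$, fix a representation \eqref{eq:height} and define
\[
\Pi F(z)=e(\kappa|z|^2)\ \E_{a\in(\Z[i]/q)^\times}e\big(P_0(\bar aa^{-1}z)/q\big)\ \E_{|\zeta|=1}e\big(P_\infty(\zeta z/N)\big).
\]
This is unchanged if $P_0$ and $q$ are multiplied by the same positive integer. For all other $P$, put $\Pi F=0$. We claim that any two such products satisfy
\begin{equation}\label{eq:gram}
B(F,F')=\E_\D\,\Pi F\,\ol{\Pi F'}+O(\delta),\qquad \E_\D F=\E_\D\Pi F+O(\delta).
\end{equation}
The lemma follows from the claim, since $\E_\D|\sum_jc_j\Pi F_j|^2\ge|\E_\D\sum_jc_j\Pi F_j|^2$.

In the phase of $F(\alpha\beta)\ol{F'(\bar\alpha\beta)}$, the coefficients of $u^2s^2$, $v^2s^2$ and $uvst$ are
\[
\kappa-\kappa',\qquad\kappa-\kappa'+\lambda-\lambda',\qquad2(\lambda+\lambda').
\]
Those of $us,vt,ut,vs$ are, up to sign, the four numbers $\gamma_j\pm\gamma_j'$. Put $K(z)=(\kappa-\kappa')|z|^2$. By Corollary~\ref{cor:weyl}(b), we have $|B(F,F')|\le\delta$ unless $P$, $P'$ and $K$ all have height at most $Q$. This proves the first part of \eqref{eq:gram} when $P$ or $P'$ has height greater than $Q$.

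Suppose next that $P$ and $P'$ have height at most $Q$, and $K$ has height greater than $Q^4$. Then $\Pi F\,\ol{\Pi F'}$ is an average of functions $e(K+P'')$ with $P''$ of height $O(Q^2)$. Each $K+P''$ has height greater than $Q$, so both sides are $O(\delta)$ by Corollary~\ref{cor:weyl}(a).

In the remaining case, $e(K)$, $e(P)$ and $e(P')$ each factor as a function of $z$ modulo a common $q\le R$, times an $O(Q^4)$-Lipschitz function of $z/N$. Split the sum over $\beta$ into classes modulo $q$ and replace it by an integral, with error $O(R^2/T)$. Then apply \eqref{eq:W}. Since $R^4/H\le\delta$, we find that $B(F,F')$ is within $O(\delta)$ of a product of two averages of the form
\[
\E_{z,\zeta}\,k(z)g(z)\ol{g'(\zeta z)},
\]
where $k,g,g'$ are the corresponding factors of $e(K),e(P),e(P')$. In the first average, $z=\alpha\beta$ is uniform in $\Z[i]/q$, because $\alpha$ is now a unit, and $\zeta$ is uniform in the group $\{\bar aa^{-1}\}$. In the second, $z$ is uniform in the unit disc and $\zeta$ in the unit circle. In both cases the group of $\zeta$'s preserves $k$ and the distribution of $z$. So the average equals
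\[
\E_z\,k(z)\,\E_\zeta g(\zeta z)\,\ol{\E_\zeta g'(\zeta z)}.
\]
The product of these two expressions is $\E_\D\Pi F\,\ol{\Pi F'}+O(\delta)$, again by comparing a sum with an integral.

The second part of \eqref{eq:gram} follows from the same three cases with $F'=1$. In the first two, both sides are $O(\delta)$ by Corollary~\ref{cor:weyl}(a). In the third, both sides are within $O(\delta)$ of the product of the two averages $\E_zk(z)g(z)$.
\end{proof}

\section{An inverse theorem}\label{sec:inv}

For functions $f_1,\dots,f_4$ on $I$, define
\[
\Lambda_\alpha(f_1,f_2,f_3,f_4)=\frac{|\alpha|^2}{\pi N^2}\sum_{|\alpha\beta|\le N}\prod_{j=1}^4f_j(L_j),\qquad\Lambda^*=\E_{\alpha\in\cA}|\Lambda_\alpha|.
\]

\begin{theorem}\label{thm:inv}
If $f_1,\dots,f_4$ are bounded and $\Lambda^*(f_1,f_2,f_3,f_4)\gtrsim1$, then for each $j$ there is a quadratic phase $\chi$ with $|\E_If_j\ol\chi|\gtrsim1$.
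\end{theorem}

The substitutions $\alpha\mapsto\bar\alpha$ and $\beta\mapsto i\beta$ permute the forms $L_j$ transitively, up to sign. So anything proved for $f_1$ holds in the other three positions as well.

\begin{lemma}\label{lem:U3}
Under the hypotheses of Theorem~\ref{thm:inv}, $\|f_1\|_{1,1,1}\gtrsim1$.
\end{lemma}

\begin{proof}
We may assume that all $|f_j|\le1$. Fix $\alpha$ and let $g=\gcd(u,v)$. On the integer kernel of $L_j$, the form $L_1$ takes the values $m_j\Z$, where
\[
m_2=(u^2+v^2)/g,\qquad m_3=2|uv|/g,\qquad m_4=|u^2-v^2|/g.
\]
Let $\Sigma=\sum_{\beta\in\Z^2}\prod_jf_j(L_j)$, and write $\Delta_hf(x)=f(x)\ol{f(x+h)}$. We remove $f_4$ and then $f_3$ by Cauchy--Schwarz over the values of $L_4$ and $L_3$. Only shifts $|h_j|\le2N$ contribute, and we obtain
\[
|\Sigma|^4\ll\frac{N^4}{m_4}\sum_{h_3\in m_3\Z}\ \sum_{h_4\in m_4\Z}\ \sum_{y\in I}\Big|\sum_{\beta:\,L_2=y}\Delta_{h_3}\Delta_{h_4}f_1(L_1)\Big|.
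\]
In a non-empty inner sum, $L_1$ runs over a residue class modulo $m_2$. This class determines $y$ modulo $m_2$, because $\alpha\Z[i]\cap\Z=m_2\Z$. So each class occurs $O(N/m_2)$ times, and another application of Cauchy--Schwarz gives
\[
|\Sigma|^8\ll N^{16}m_2^{-2}m_3^{-2}m_4^{-4}\|f_1\|^8_{m_2,m_3,m_4}.
\]
By Fourier inversion, the cutoff $L_1^2+L_2^2\le N^2$ is a superposition of functions $e(\theta L_1^2)e(\theta L_2^2)$ of total mass $O(\log N)$. Multiplying $f_1$ by $e(\theta x^2)$ does not change the norm above. Hence
\[
|\Lambda_\alpha|\ll\frac{H^2\log N}{\min_jm_j}\|f_1\|_{d,d,d},\qquad d=(u^2+v^2)\cdot2|uv|\cdot|u^2-v^2|\le H^6.
\]

Now choose $\alpha\in\cA$ at random. By the divisor bound, each of the three displayed factors of $d$ takes any given value in $[1,H^2]$ with probability at most $H^{-2}N^{o(1)}$. Also $\mathbb P(g>K)\ll1/K$. Thus a dense set of $\alpha$ has both $|\Lambda_\alpha|\gtrsim1$ and $\min_jm_j\gtrsim H^2$, and so $\E\|f_1\|_{d,d,d}\gtrsim1$. Moreover, each of the three factors is divisible by a given $k$ with probability at most $N^{o(1)}/k$. If $d_1,d_2,\dots$ are independent copies of $d$, summing over the divisors of $d_2$ gives
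\begin{equation}\label{eq:spread}
\mathbb P(\gcd(d_1,d_2)>K)\le N^{o(1)}K^{-1/3}.
\end{equation}

Let $k\le4$, and let each of $a,b,c$ be either $1$ or $d_1\cdots d_k$. Let $(a',b',c')$ be an independent copy of $(a,b,c)$. If $\E\|f_1\|_{a,b,c}\gtrsim1$, then $f_1$ correlates with $\E\,\cD_{a,b,c}f_1$. Cauchy--Schwarz and \eqref{eq:concat}, which applies as $H^{48}\le N$, give $\E\|f_1\|_{aa',bb',\gcd(c,c')}\gtrsim1$. By \eqref{eq:spread} we may restrict to $\gcd(c,c')\lesssim1$, and then \eqref{eq:gcd} gives $\E\|f_1\|_{aa',bb',1}\gtrsim1$. Using this three times, together with symmetry, we pass from $(d_1,d_1,d_1)$ to $(d_1d_2,d_1d_2,1)$, then to $(d_1d_2d_3d_4,1,1)$, and finally to $(1,1,1)$.
\end{proof}

The next two lemmas will show that the map $\phi$ of Theorem~\ref{thm:gowers} is, in our situation, close to a linear function on a dense set.

\begin{lemma}\label{lem:bil}
Let $a_v,b_u\in\T$, and suppose that $\|ua_v+vb_u\|\lesssim1/T$ for all $(u,v)$ in a dense set $E\subset[-2H,2H]^2$. Then there are $u_0,\theta,\gamma$ such that $\gtrsim H$ values of $v$ satisfy both $(u_0,v)\in E$ and $\|a_v-\theta v-\gamma\|\lesssim1/N$.
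\end{lemma}

\begin{proof}
By Cauchy--Schwarz, a dense set of pairs $(u_0,u_1)$ have $\gtrsim H$ common neighbours $v$ in $E$. Choose one with $|u_0|\gtrsim H$ and $q=\gcd(u_0,u_1)\lesssim1$, and restrict to its common neighbours. Write $q=x_0u_0+x_1u_1$ with integers $x_i\ll H$, and put $\theta_0=-x_0b_{u_0}-x_1b_{u_1}$. Then $qa_v=\theta_0v+\eps_v$ in $\T$, with real $|\eps_v|\lesssim H/T$. Putting $\sigma=u_0\theta_0+qb_{u_0}$, the hypothesis gives
\[
\|u_0\eps_v+v\sigma\|\lesssim1/T.
\]
In particular $\|v\sigma\|\lesssim H^2/T$. By Theorem~\ref{thm:classical}(b), $\sigma=p/q'+\sigma'$ with $q'\lesssim1$ and $|\sigma'|\lesssim H/T$. Then $\|vp/q'\|\lesssim H^2/T$, which forces $vp/q'\in\Z$. So $|u_0\eps_v+v\sigma'|\lesssim1/T$ holds for real numbers. It follows that $\|qa_v-(\theta_0-\sigma'/u_0)v\|\lesssim1/N$, and we divide by $q$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $S,\phi,\Gamma$ be as in Theorem~\ref{thm:gowers}. Suppose that for a dense set of integers $|t|\le T$ there are $\theta_t,\gamma_t$ and a dense set $V_t\subset[-H,H]$ with the following property: for each $v\in V_t$, the set $\Gamma-\Gamma$ contains a point $(vt,\xi)$ with $\|\xi-\theta_tv-\gamma_t\|\lesssim1/N$. Then there are $\lambda,\gamma$ with $\|\phi(k)-\lambda k-\gamma\|\lesssim1/N$ for a dense set of $k\in S$.
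\end{lemma}

\begin{proof}
Let $m=400$. For $\mathbf t=(t_1,\dots,t_m)\ne0$, let $\mathcal L=\{\mathbf v\in\Z^m:\mathbf v\cdot\mathbf t=0\}$. This lattice has rank $m-1$ and determinant $|\mathbf t|/\gcd(t_1,\dots,t_m)$. The number of $\mathbf t\in[-T,T]^m$ for which $\mathcal L$ has a non-zero vector of length at most $\ell$ is $O(\ell^mT^{m-1})$. Hence we can choose all the $t_i$ in the given dense set so that $\det\mathcal L\gtrsim T$ and every non-zero vector of $\mathcal L$ has length $\gtrsim T^{1/m}$.

By Minkowski's reduction theory, $\mathcal L$ has a basis $b_1,\dots,b_{m-1}$ with $\prod_i|b_i|\ll\det\mathcal L\ll T$. Such a basis satisfies
\begin{equation}\label{eq:orth}
\sum_i|x_i||b_i|\ll\Big|\sum_ix_ib_i\Big|\qquad(x_i\in\mathbb R),
\end{equation}
and our choice of $\mathbf t$ gives $|b_i|\lesssim T^{2/m}\le H^{1/2}$.

Let $V=\prod_iV_{t_i}$, $\theta=(\theta_{t_1},\dots,\theta_{t_m})$ and $\gamma_0=\sum_i\gamma_{t_i}$. For each $\mathbf v\in V$, the set $m\Gamma-m\Gamma$ contains a point $(\mathbf v\cdot\mathbf t,\xi_{\mathbf v})$ with
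\[
\|\xi_{\mathbf v}-\mathbf v\cdot\theta-\gamma_0\|\lesssim1/N.
\]
The cube $[-H,H]^m$ meets $O(|b_i|H^{m-1})$ cosets of $\Z b_i$, so one coset contains $\gtrsim H/|b_i|$ elements of $V$. The corresponding points lie in a single fibre, so $\gtrsim H/|b_i|$ of these elements have the same $\xi_{\mathbf v}$. Therefore $\|jb_i\cdot\theta\|\lesssim1/N$ for $\gtrsim H/|b_i|$ integers $j\ll H/|b_i|$. By Theorem~\ref{thm:classical}(b), there is $q\lesssim1$ with $\|qb_i\cdot\theta\|\lesssim|b_i|/(HN)$ for all $i$.

By \eqref{eq:orth}, there is a real vector $\eps$ with $|\eps|\lesssim1/(HN)$ such that $b_i\cdot(q\theta-\eps)\in\Z$ for all $i$. The homomorphism $\mathbf v\mapsto\mathbf v\cdot(q\theta-\eps)$ from $\Z^m$ to $\T$ vanishes on $\mathcal L$. It therefore equals $\lambda_0\mathbf v\cdot\mathbf t$ for some real $\lambda_0$, and so
\[
\|q\xi_{\mathbf v}-\lambda_0\mathbf v\cdot\mathbf t-q\gamma_0\|\lesssim1/N\qquad(\mathbf v\in V).
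\]
By \eqref{eq:orth} again, each value of $\mathbf v\cdot\mathbf t$ occurs $\ll\prod_i(H/|b_i|)\lesssim H^{m-1}/T$ times, so $\gtrsim N$ values occur. Dividing by $q$, we obtain $\lambda,\gamma_1$ and a set $X\subset m\Gamma-m\Gamma$ of $\gtrsim N$ points $(k,\xi)$ with $\|\xi-\lambda k-\gamma_1\|\lesssim1/N$. Since $|\Gamma-X|\lesssim N$, some translate of $X$ contains $\gtrsim N$ points of $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:weak}
Under the hypotheses of Theorem~\ref{thm:inv}, there is a quadratic phase $\chi$ with $\Lambda^*(\chi,f_2,f_3,f_4)\gtrsim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: dual functions.} Choose $|w(\alpha)|=1$ so that $\Lambda=\E_\alpha w(\alpha)\Lambda_\alpha$ agrees with $\Lambda^*$ at $(f_1,\dots,f_4)$. Define $D_1$ on $I$ by
\[
\Lambda(h,f_2,f_3,f_4)=\E_Ih\ol{D_1}\qquad\text{for all }h.
\]
By the divisor bound in $\Z[i]$, each value of $L_1$ comes from at most $N^{1+o(1)}$ pairs $(\alpha,\beta)$, so $D_1$ is bounded. Since $\Lambda(D_1,f_2,f_3,f_4)=\|D_1\|_2^2\gtrsim1$, Lemma~\ref{lem:U3} gives $\|D_1\|_{1,1,1}\gtrsim1$. Take $S_1,\phi_1,\Gamma_1$ from Theorem~\ref{thm:gowers}. For suitable $|c_1(k)|=1$, the bounded function
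\[
g_1(x)=\frac1N\sum_{k\in S_1}c_1(k)D_1(x+k)e(\phi_1(k)x)\qquad(x\in\Z)
\]
satisfies $\Lambda(g_1,f_2,f_3,f_4)=\E_Ig_1\ol{D_1}\gtrsim1$. Repeating this in the other three positions in turn, we obtain $D_j,S_j,\phi_j,\Gamma_j,g_j$ with $\Lambda(g_1,g_2,g_3,g_4)\gtrsim1$. It is enough to show that $D_1$ correlates with a quadratic phase.

\emph{Step 2: two relations between frequencies.} Let $1\le r\le\delta^CT$ with $C$ large. Replacing $\beta$ by $\beta+ir$ in the summand has a negligible effect on $\Lambda_\alpha(g_1,\dots,g_4)$. It adds $h_j$ to $L_j$, where $(h_1,h_2,h_3,h_4)=(-vr,ur,vr,ur)$. Moreover
\[
g_j(x+h_j)=\frac1N\sum_{k:\,k-h_j\in S_j}c_j(k,h_j)D_j(x+k)e(\phi_j(k-h_j)x),
\]
where $|c_j(k,h_j)|=1$. We expand and pigeonhole in the four values of $k$. This gives $k_1,\dots,k_4$ such that, for a dense set of $(\alpha,r)$, all $k_j-h_j\in S_j$ and
\[
\Big|\sum_{|\alpha\beta|\le N}\ \prod_jD_j(L_j+k_j)\cdot e\Big(\sum_j\phi_j(k_j-h_j)L_j\Big)\Big|\gtrsim T^2.
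\]
This is a Fourier coefficient of a function of $\beta$ which does not depend on $r$. By Theorem~\ref{thm:classical}(c) and Cauchy--Schwarz, for a dense set of $(\alpha,r,r')$ the frequencies belonging to $r$ and $r'$ differ by $O(1/T)$. For a dense set of pairs $(r,r')$, this holds for a dense set of $\alpha$. Fix such a pair and put
\begin{align*}
a_v&=\phi_1(k_1+vr)-\phi_1(k_1+vr'),& b_u&=\phi_2(k_2-ur)-\phi_2(k_2-ur'),\\
a_v'&=\phi_3(k_3-vr)-\phi_3(k_3-vr'),& b_u'&=\phi_4(k_4-ur)-\phi_4(k_4-ur').
\end{align*}
Comparing the coefficients of $s$ and of $t$, we find that a dense set of $(u,v)$ satisfies
\begin{align}
\|u(a_v+a_v')+v(b_u-b_u')\|&\ll1/T,\label{eq:R1}\\
\|v(a_v'-a_v)+u(b_u+b_u')\|&\ll1/T.\label{eq:R2}
\end{align}

\emph{Step 3: solving the relations.} Call a function of $v$ \emph{affine} on a set if it is within $\lesssim1/N$ of some $\theta v+\gamma$ there. Apply Lemma~\ref{lem:bil} to \eqref{eq:R1}. It gives a dense set $V$ on which $a_v+a_v'$ is affine and on which \eqref{eq:R2} holds with a fixed $u$. Thus, with $\rho_v=a_v'-a_v$, the function $v\rho_v$ is constant on $V$ up to $O(1/T)$.

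The fibres of $2\Gamma_1-2\Gamma_1$ and $2\Gamma_3-2\Gamma_3$ have $\lesssim1$ points, so $(v+v',\rho_v+\rho_{v'})$ takes $\lesssim H$ values on $V^2$. By Cauchy--Schwarz, there are $v_0\in V$ and a dense set of $(x,y)$ such that $v_0+x$, $v_0+y$ and $v_0+x+y$ lie in $V$ and
\[
\rho_{v_0+x+y}=\rho_{v_0}+\sigma_x+\sigma_y,\qquad\text{where }\sigma_x=\rho_{v_0+x}-\rho_{v_0}.
\]
The alternating sum of $v\rho_v$ over these four points is $y\sigma_x+x\sigma_y$. Hence $\|y\sigma_x+x\sigma_y\|\ll1/T$, and Lemma~\ref{lem:bil} shows that $\rho_v$ is affine on a dense subset of $V$. So is $2a_v=(a_v+a_v')-\rho_v$. Dividing by $2$, we see that $a_v$ is affine on a dense set.

\emph{Step 4: the quadratic phase.} We have $(v(r-r'),a_v)\in\Gamma_1-\Gamma_1$, and the differences $r-r'$ form a dense subset of $[-T,T]$. So Lemma~\ref{lem:line} applies to $\Gamma_1$. By pigeonholing and adjusting $\gamma$, we may reduce the error in its conclusion to $\delta^C/N$ with $C$ large. Put $F(x)=D_1(x)e(\lambda x^2/2)$ and $\widehat F(\xi)=\sum_xF(x)e(-\xi x)$. Then
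\[
N^3\lesssim\sum_k\Big|\sum_xF(x+k)\ol{F(x)}e(\gamma x)\Big|^2=\int_\T|\widehat F(\xi)|^2|\widehat F(\xi+\gamma)|^2\,d\xi\lesssim N\sup|\widehat F|^2.
\]
Thus $D_1$ correlates with a quadratic phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Applying Lemma~\ref{lem:weak} in positions $2,3,4$ gives quadratic phases with $\Lambda^*(f_1,\chi_2,\chi_3,\chi_4)\gtrsim1$. A further application gives $\Lambda^*(\chi_1,\chi_2,\chi_3,\chi_4)\gtrsim1$. Write $\prod_j\chi_j(L_j)=e(\Phi(\alpha,\beta))$. By Corollary~\ref{cor:weyl}(b), there is $q\lesssim1$ with
\begin{equation}\label{eq:slow}
\|\Phi(\alpha,\beta+q\beta')-\Phi(\alpha,\beta)\|\lesssim|\beta'|/T\qquad(\alpha\in\cA,\ |\beta|,|\beta'|\le2T).
\end{equation}
Put $h=f_1\ol{\chi_1}$. We can fix $\alpha$ with $g=\gcd(u,v)\lesssim1$ and
\[
\Big|\sum_{|\alpha\beta|\le N}h(L_1)e(\Phi(\alpha,\beta))\Big|\gtrsim T^2.
\]
For $1\le j\le J=\lfloor\delta^CN\rfloor$, choose an integer point $\beta_j$ on the line $L_1=gj$ with $|\beta_j|\ll gj/H+H$. Replace $\beta$ by $\beta+q\beta_j$ in the summand. If $C$ is large, \eqref{eq:slow} shows that $h(L_1)$ can be replaced by $h(L_1+qgj)$ with negligible error. Averaging over $j$, we find $x$ with $|\sum_{j\le J}h(x+qgj)|\gtrsim N$. The Fourier transform of the indicator function of this progression has $L^1$ norm $O(\log N)$. Hence $|\widehat h(\xi)|\gtrsim N$ for some $\xi$, as required.
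\end{proof}

\section{Sidon sets of squares}\label{sec:sidon}

With $B$ as in Lemma~\ref{lem:pos}, define for functions $f,g$ on $I$
\[
\cE(f,g)=\operatorname{Re}B(f\otimes g,f\otimes g)-|\E_\D f\otimes g|^2.
\]
Note that $B_\alpha(f\otimes g,f\otimes g)=\Lambda_\alpha(f,g,\bar f,\bar g)$. To use Lemma~\ref{lem:pos}, we must replace both copies of $f$ by the same combination of quadratic phases. We do so with a variant of the decompositions in~\cite{Go10}.

\begin{lemma}\label{lem:replace}
If $|f|\le1$, then there is a linear combination $f'$ of quadratic phases, whose coefficients have absolute sum $\lesssim1$, such that for all $|g|\le1$,
\[
|\cE(f,g)-\cE(f',g)|+|\cE(g,f)-\cE(g,f')|\le\delta N^{o(1)}.
\]
\end{lemma}

\begin{proof}
Let $\eps=\delta^C$ with $C$ large. Let $\mathcal K$ be the set of functions $f'+f''$ on $I$, where $f'$ is a combination of quadratic phases with coefficients of absolute sum at most $1/\eps$, and $\|f''\|_1\le\delta$. This set is compact and convex, and it contains $0$. Let $f_0=f'+f''$ be its nearest point to $f$ in $L^2$, and put $h=f-f_0$. Then $\|h\|_2\le1$, and every $k\in\mathcal K$ satisfies
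\[
\operatorname{Re}\E\,h\bar k\le\operatorname{Re}\E\,h\ol{f_0}\le\operatorname{Re}\E\,h\bar f\le1.
\]
Consequently $\|h\|_\infty\le1/\delta$, and $|\E\,h\ol\chi|\le\eps$ for every quadratic phase $\chi$. Also $\|f_0\|_\infty\le2/\delta$ and $\|f_0\|_1,\|f'\|_1\le3$.

The bounds on $\|h\|_\infty$ and $\|f_0\|_\infty$ do not depend on $C$. So if $C$ is large, Theorem~\ref{thm:inv} gives
\[
\Lambda^*(h,g,\bar f,\bar g)+\Lambda^*(f_0,g,\bar h,\bar g)\le\delta.
\]
This lets us replace $f$ by $f_0$ in $B(f\otimes g,f\otimes g)$, with error $\delta N^{o(1)}$.

Next, $L_3+L_1=2us$ and $L_3-L_1=2vt$. Thus each value of $(L_1,L_3)$ comes from at most $N^{o(1)}$ pairs $(\alpha,\beta)$ with $st\ne0$. It follows that
\[
\Lambda^*(f_1,g,f_3,\bar g)\le N^{o(1)}\|f_1\|_1\|f_3\|_1+O(\|f_1\|_\infty\|f_3\|_\infty/T).
\]
Since $f_0,f',f''$ are bounded and $\|f''\|_1\le\delta$, we may replace $f_0$ by $f'$ with error $\delta N^{o(1)}$.

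Finally, the sum of $h$ over any interval is $O(\eps N\log N)$. Hence $\E_\D(f-f')\otimes g\ll\delta+\eps\log N$. This proves the bound for $\cE(f,g)$. The bound for $\cE(g,f)$ is proved in the same way, using $L_2$ and $L_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f=1_{A_1}$ and $g=1_{A_2}$. Lemma~\ref{lem:replace} gives $f'$, with coefficients of absolute sum at most $M=\delta^{-C}$. Apply the lemma again to $g$, with $\delta/M^2$ in place of $\delta$, to get $g'$. Since $|f'|\le M$ and $\cE$ is homogeneous of degree two in each argument,
\[
|\cE(f,g)-\cE(f',g')|\le\delta N^{o(1)}.
\]
The coefficients of $f'\otimes g'$ have absolute sum $\lesssim1$. If $\tau$ is small in terms of $c_0$, Lemma~\ref{lem:pos} gives $\cE(f',g')\ge-\delta$. As $A_1\times A_2\subset\D$, we conclude that
\[
B(f\otimes g,f\otimes g)\ge\big(|A_1||A_2|/|\D|\big)^2-N^{-\tau+o(1)}.
\]
Take $c=\tau/5$, so that the first term dominates. Since $|W|\le N^{o(1)}$, at least $|A_1|^2|A_2|^2N^{-2-o(1)}$ pairs $(\alpha,\beta)$ have both $z=\alpha\beta$ and $z'=\bar\alpha\beta$ in $A_1\times A_2$.

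Discard the $O(H^2T)$ pairs with $st(s^2-t^2)=0$. For the remaining pairs, neither $\bar\alpha/\alpha$ nor $\bar\beta/\beta$ is a power of $i$. So $z'\notin\{z,i\bar z\}$, which means that $|z|=|z'|$ is a non-trivial solution. Each solution arises at most $N^{o(1)}$ times, by the divisor bound. This proves the counting statement, and the case $A_1=A_2$ gives the bound for Sidon sets.
\end{proof}

\section{Isosceles-free sets}\label{sec:iso}

Here linear Fourier analysis is enough. We work in $G=\Z[i]/2N$, with characters $e_\xi(x)=e(\xi\cdot x)$ and Fourier coefficients $\widehat f(\xi)=\E_Gf\ol{e_\xi}$. Let $\fM(Q)$ be the set of frequencies $\xi$ for which $\xi\cdot z$ has height at most $Q$. Then $|\fM(Q)|\ll Q^5$. For a real weight $w$ on $\cA$, put
\[
\cI_w(f_0,f_1,f_2)=\E_{x\in G}f_0(x)\,\E_{\alpha\in\cA}w(\alpha)B_\alpha\big(f_1(x+\cdot),f_2(x+\cdot)\big).
\]

\begin{lemma}\label{lem:minor}
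There is $Q\lesssim1$ with the following property. Suppose that $|w|,|f_0|\le1$ and $\|f_1\|_2,\|f_2\|_2\le1$, and that $\widehat{f_1}$ or $\widehat{f_2}$ vanishes on $\fM(Q)$. Then $|\cI_w(f_0,f_1,f_2)|\ll\delta$.
\end{lemma}

\begin{proof}
Let $\eps$ be a fixed positive power of $\delta$. We first prove two estimates, for a suitable $Q_\eps\lesssim1$. By Corollary~\ref{cor:weyl}(b), $\E_\alpha|B_\alpha(e_\xi,e_\eta)|\le\eps$ unless $\xi\in\fM(Q_\eps)$. Expanding $g_1$ and $g_2$ in characters therefore gives
\begin{equation}\label{eq:one}
|\cI_w(e_\zeta,g_1,g_2)|\ll\eps\|g_1\|_2\|g_2\|_2+\sum_{\xi\in\fM(Q_\eps)}|\widehat{g_1}(\xi)||\widehat{g_2}(\xi+\zeta)|.
\end{equation}
Secondly, if $\widehat{g_0}$ vanishes on $\fM(Q_\eps)$, then
\begin{equation}\label{eq:two}
|\cI_w(g_0,g_1,g_2)|\ll\eps\|g_0\|_2\|g_1\|_2\|g_2\|_\infty.
\end{equation}
To see this, write the three vertices as $y-u\beta$ and $y\pm iv\beta$. Cauchy--Schwarz in $(y,v,\beta)$ and Parseval's identity give
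\[
|\cI_w(g_0,g_1,g_2)|^2\ll\frac{\|g_1\|_2^2\|g_2\|_\infty^2}{N^2}\sum_\zeta|\widehat{g_0}(\zeta)|^2\,\E_{|v|\le H}\sum_{|u|,|u'|\le H}\Big|\sum_{\beta}e((u'-u)\zeta\cdot\beta)\Big|.
\]
Here $\beta$ ranges over a possibly empty disc about $0$ of radius at most $2T$, depending on $u,u',v$. For $\zeta\notin\fM(Q_\eps)$, Corollary~\ref{cor:weyl}(b) with $a=(u,u')$ bounds the sum over $u,u'$ by $\eps^2N^2$. This proves \eqref{eq:two}.

Since $B_\alpha(F,F')=\ol{B_{\bar\alpha}(F',F)}$, we may assume that it is $\widehat{f_1}$ which vanishes on $\fM(Q)$. Let $K=Q_\delta^5/\delta$. Write $f_2=g+g'$, where $g$ is the restriction of $f_2$ to the set where $|f_2|\le K$. Then $\|g'\|_1\le1/K$, so \eqref{eq:one} gives
\[
|\cI_w(f_0,f_1,g')|\le\cI_1(1,|f_1|,|g'|)\ll\delta.
\]
Let $Q'=Q_{\delta/K}$. By \eqref{eq:two}, the frequencies of $f_0$ outside $\fM(Q')$ contribute $O(\delta)$ to $\cI_w(f_0,f_1,g)$. Finally take $Q=Q_\eps$ with $\eps=\delta/Q'^5$. By \eqref{eq:one}, each of the $O(Q'^5)$ remaining frequencies contributes $O(\eps)$.
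\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $f=1_S$, viewed as a function on $G$. Let $f'$ be its Fourier projection to $\fM(Q)$, where $Q\lesssim1$ is large enough for Lemma~\ref{lem:minor}. Two applications of that lemma give
\[
|\cI_W(f,f,f)-\cI_W(f,f',f')|\le\delta N^{o(1)}.
\]
For each $x$, Lemma~\ref{lem:pos} applies to $f'(x+\cdot)$ with $M\ll Q^5$. Since $f\ge0$, we get
\[
\operatorname{Re}\cI_W(f,f',f')\ge\E_xf(x)\big|\E_{z\in\D}f'(x+z)\big|^2-O(Q^{10}N^{-c_0}).
\]
The error is at most $\delta$ if $\tau$ is small. By Corollary~\ref{cor:weyl}(a), we may assume that $Q$ was chosen so that $|\E_\D e_\xi|\le\delta$ outside $\fM(Q)$. By Parseval's identity we can then replace $f'$ by $f$ on the right, with error $O(\delta)$. For $x\in S$ we have $\E_{z\in\D}f(x+z)=|S|/|\D|$. Therefore
\[
\cI_W(f,f,f)\ge\frac{|S|^3}{|G||\D|^2}-N^{-\tau+o(1)}.
\]
Take $c=\tau/4$. Then there are at least $|S|^3N^{-2-o(1)}$ triples $(x,\alpha,\beta)$ for which $x$, $x+\alpha\beta$ and $x+\bar\alpha\beta$ lie in $S$. There is no wrap-around, because $N+n<2N$. Only $O(N^2H^2)$ of the triples have $\beta=0$. Each of the others gives a non-degenerate isosceles triangle, since $\bar\alpha/\alpha$ is not real. By the divisor bound, each triangle arises at most $N^{o(1)}$ times.
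\end{proof}

\section{Concluding remarks}

The constants $c$ are effective but small, and we have not computed them. The gaps to the lower bounds $n^{2/3}$ and $n$ remain wide.

Our argument does not give a power saving for the problem of Erd\H{o}s and Guy~\cite{EG} on subsets of $[n]^2$ with all distances distinct. Such sets have density $O(1/n)$, far below the range of our error terms. It also does not apply to the rhombus-free sets studied in~\cite{CFR}, for which we know no analogue of Lemma~\ref{lem:pos}.

\end{document}
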